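\documentclass[leqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}
\setlist[description]{font=\normalfont\itshape}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introproblem}{Problem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rM}{\mathrm{M}}
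\newcommand{\Dinf}{\mathrm{D}_\infty}
\newcommand{\Cstar}{\mathrm{C}^*}
\newcommand{\vphi}{\varphi}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\con}{con}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}

\begin{center}
{\LARGE The unitary dual and the Plancherel formula\\[0.3em] of boundary transitive groups acting on trees}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
\begin{minipage}{0.85\linewidth}
\textbf{Abstract}. We describe the irreducible unitary representations of an arbitrary closed group of automorphisms of a thick locally finite tree acting 2-transitively on the boundary. Every connected component of the unitary dual is a point, a circle, or an interval with doubled endpoints. The points are compactly induced, and the other components come from principal series. On each component, the Plancherel measure, the discrete series and the complementary series are given by explicit formulas involving at most four irreducible representations of maximal compact subgroups. These groups were recently shown to be of type I by Houdayer and Morando, but their duals were known only for special families.
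\end{minipage}
\end{center}

\section{Introduction}

Call a second countable totally disconnected locally compact group \emph{boundary transitive} if it acts properly on a thick locally finite tree $T$ and 2-transitively on $\partial T$. The simple algebraic groups of rank one over non-Archimedean local fields are boundary transitive. So are the full automorphism groups of semi-regular trees, the Burger--Mozes groups with 2-transitive local action \cite{BM}, and the complete Kac--Moody groups of rank two over finite fields. It is an old question how much of the harmonic analysis of the algebraic examples is forced by the action on the tree alone.

Work on this question has centred on the type I conjecture \cite{Ne,HR}, which predicts that boundary transitive groups are of type I. Houdayer and Raum \cite{HR} brought free products of von Neumann algebras into the subject and proved a partial converse, which was completed by Caprace, Kalantar and Monod \cite{CKM}. The conjecture itself has now been proved by Houdayer and Morando \cite{HM}, with the stronger conclusion of uniform admissibility. The type I property guarantees that the following problem is well posed, but it does not solve it.

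\begin{introproblem}\label{prob:dual}
Describe the unitary dual and the Plancherel measure of a boundary transitive group.
\end{introproblem}

Two kinds of answers are known. Olshanskii \cite{Ol} treated $\Aut(T)$, see also \cite{FN}. His method was extended to groups with Tits' independence property by Amann \cite{Am} and to Radu groups by Semal \cite{Sem}. It needs many elements acting independently on different parts of the tree, and it finds a single continuous family of representations. Algebraic groups have infinitely many such families. They are covered by the theory of Harish-Chandra and Bernstein \cite{Wa,Ber}, by Solleveld's description of Bernstein blocks \cite{So}, and by Weissman's theorem that supercuspidal representations in rank one are compactly induced \cite{We}. In this article we answer Problem~\ref{prob:dual} for all boundary transitive groups at once. We write $\Dinf$ for the infinite dihedral group.

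\begin{introtheorem}\label{thm:A}
Let $G$ be boundary transitive. The maximal group $\Cstar$-algebra of $G$ is a $c_0$-direct sum of ideals, each of which is Morita equivalent to
\[
\CC, \qquad \Cstar(\ZZ) \qquad\text{or}\qquad \Cstar(\Dinf).
\]
Hence the unitary dual of $G$ is a topological disjoint union of points, circles, and intervals with doubled endpoints. The category of smooth representations of $G$ is the corresponding product of module categories over $\CC$, $\CC[\ZZ]$ and $\CC[\Dinf]$.
\end{introtheorem}

We call these summands \emph{cuspidal}, \emph{circle} and \emph{dihedral blocks}. Each of them is controlled by very few representations of compact subgroups, which play a role similar to Vogan's minimal $K$-types \cite{Vo}. A \emph{type} of $G$ is an irreducible representation $\sigma$ of a maximal compact subgroup $K$. We write $\ind \sigma$ for the compactly induced representation of $G$. Given a Haar measure $\mu$, the \emph{weight} of $\sigma$ is
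\[
d(\sigma) = \dim \sigma / \mu(K).
\]

\begin{introtheorem}\label{thm:B}
Let $G$ be boundary transitive. The irreducible unitary representations in a block, and the Plancherel measure on them, are as follows.
\begin{enumerate}
\item A cuspidal block consists of one representation, which is $\ind \sigma$ for a type $\sigma$. Its Plancherel mass is $d(\sigma)$.
\item A circle block consists of representations $\pi_z$ with $|z| = 1$. There is a type $\sigma$ which occurs once in each $\pi_z$ and does not occur in other blocks. The Plancherel measure is $d(\sigma)$ times the Haar probability measure of the circle.
\item A dihedral block has four types $\sigma_1, \dots, \sigma_4$, which do not occur in other blocks and satisfy $\ind\sigma_1 \oplus \ind \sigma_2 \cong \ind\sigma_3 \oplus \ind \sigma_4$. It consists of representations $\pi_t$ with $0<t<1$, which contain each of these types once, and of four representations $\pi_{ij}$ with $i \in \{1,2\}$, $j \in \{3,4\}$, which contain $\sigma_i$ and $\sigma_j$ once and do not contain the other two. Put
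\[
d_i = d(\sigma_i), \qquad D = d_1 + d_2 = d_3 + d_4, \qquad t_\pm = \bigl(\sqrt{d_1d_4} \pm \sqrt{d_2d_3}\bigr)^2 / D^2 .
\]
Then the Plancherel measure is
\begin{equation}\label{eq:plancherel}
\frac{D\sqrt{(t_+ - t)(t - t_-)}}{2\pi\, t(1-t)}\, 1_{[t_-,t_+]}(t) \, \mathrm{d}t \; + \; \sum_{i,j} \max(d_i + d_j - D, 0)\, \delta_{\pi_{ij}} .
\end{equation}
In particular, $\pi_t$ is tempered if and only if $t_- \leq t \leq t_+$. The representation $\pi_{ij}$ is tempered if and only if $d_i + d_j \geq D$, and square integrable if and only if $d_i + d_j > D$.
\end{enumerate}
\end{introtheorem}

The irreducible smooth representations are given by the same list, with $z \in \CC^\times$ and $t \in \CC \setminus \{0,1\}$.

Our next result realises the non-cuspidal blocks on the boundary. Let $P$ be the stabiliser of the repelling end of a hyperbolic element, and let $N \unlhd P$ be the closure of the contraction group of this element. The quotient $\Lambda = P/N$ takes the place of a Levi factor. It is a semi-direct product of a profinite group by $\ZZ$. Every irreducible smooth representation $\chi$ of $\Lambda$ defines a principal series representation $I(\chi)$ of $G$. The twists of $\chi$ by complex characters of $\ZZ$ form its \emph{inertial class}, which is a copy of $\CC^\times$. An element $w \in G$ reversing the axis induces an involution $\chi \mapsto \chi^w$. See Section~\ref{sec:principal} for details.

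\begin{introtheorem}\label{thm:C}
Let $G$ be boundary transitive.
\begin{enumerate}
\item An irreducible smooth representation of $G$ embeds into some $I(\chi)$ if and only if its block is not cuspidal.
\item The map $\chi \mapsto I(\chi)$ induces a bijection from inertial classes modulo $w$ onto non-cuspidal blocks. A block is dihedral if and only if its inertial class is stable under $w$.
\item For a circle block, $\chi \mapsto I(\chi)$ is a bijection from the inertial class onto $\{\pi_z \mid z \in \CC^\times\}$, and unitary $\chi$ correspond to $|z| = 1$.
\item For a dihedral block, the inertial class has a coordinate $\zeta \in \CC^\times$ such that $\chi_\zeta^w \cong \chi_{1/\zeta}$, unitary $\chi_\zeta$ correspond to $|\zeta| = 1$, and $I(\chi_\zeta)$ is reducible exactly for
\[
\zeta = \Bigl(\frac{d_1d_3}{d_2d_4}\Bigr)^{\pm 1/2} \qquad \text{and} \qquad \zeta = -\Bigl(\frac{d_1d_4}{d_2d_3}\Bigr)^{\pm 1/2}.
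\]
For all other $\zeta$ we have $I(\chi_\zeta) \cong \pi_t$, where
\begin{equation}\label{eq:t}
t = \bigl( d_1d_4 + d_2d_3 + \sqrt{d_1d_2d_3d_4}\,(\zeta + \zeta^{-1}) \bigr)/D^2 .
\end{equation}
\end{enumerate}
\end{introtheorem}

Thus the reducibility points and the ends of the complementary series are read off from four weights. Theorem~\ref{thm:C} also tells exactly for which groups Olshanskii's classification remains valid, see Corollary~\ref{cor:olshanskii}.

The decomposition into blocks exists without any transitivity assumption. In this generality it separates the representations described above from the non-amenability discovered in \cite{HR}.

\begin{introtheorem}\label{thm:D}
Let $G$ be a unimodular second countable totally disconnected locally compact group acting properly and cocompactly on a locally finite tree. Then $\Cstar(G)$ is a $c_0$-direct sum of blocks. Each block either is as in Theorems~\ref{thm:A} and~\ref{thm:B}, with types taken on stabilisers of vertices and of inverted edges, or generates a non-amenable direct summand of the group von Neumann algebra $\rL(G)$.
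\end{introtheorem}

The proof starts from induction in stages. Every irreducible representation of an edge stabiliser gives an isomorphism between two direct sums of representations $\ind \sigma$. These isomorphisms generate all intertwiners, and they behave freely with respect to the Plancherel trace. If one side of such a relation is a single type, we use the relation to eliminate that type. Since the weights can be normalised to be integers, all eliminations can be carried out by one induction. Apart from three configurations, whatever remains generates an algebra of exponential growth, whereas Hecke algebras of boundary transitive groups grow linearly.

This strategy owes much to Houdayer and Morando \cite{HM}. They use slow growth of double cosets to prove that $\rL(G)$ is amenable, and then combine integrality of traces with a sequence of ``mergers'' of atomic von Neumann algebras to prove that it is of type I. Our elimination is an algebraic counterpart of their mergers. It takes place among compactly supported functions, so it applies to all smooth and all unitary representations, and it ends with explicit generators. Presentations by invertible matrices between direct sums go back to Bergman \cite{Bg}, see also \cite{AG}. For Theorem~\ref{thm:C} we adapt the Jacquet module arguments of \cite{Ca,BZ}, using the results of Baumgartner and Willis \cite{BW} in place of unipotent radicals.

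We do not list the types in Theorem~\ref{thm:B} for individual groups. The proof determines them from the weights and the branching rules between vertex and edge stabilisers, and computing these is a question about profinite groups.

\begin{introproblem}
Compute $\Lambda$ and the weights of the blocks for the non-affine complete Kac--Moody groups of rank two.
\end{introproblem}

\section{Preliminaries}

All groups acting on trees in this article are second countable, totally disconnected and locally compact.

\subsection{Hecke algebras}

Let $G$ be unimodular with Haar measure $\mu$. We denote by $\cH = \cH(G)$ the convolution $*$-algebra of locally constant compactly supported functions on $G$. Elements of $G$ act on it as multipliers. Smooth representations of $G$ are the same as non-degenerate $\cH$-modules. The formula
\[
\vphi(f) = f(1)
\]
defines a trace on $\cH$ with $\vphi(f^*f) = \|f\|_2^2$. It is the restriction of the Plancherel trace of $\rL(G)$. For a square matrix over $\cH$, we write $\vphi$ for the sum of the traces of its diagonal entries. If $G$ is of type I, its Plancherel measure is the unique measure $\nu$ on the unitary dual with $\vphi(f) = \int \Tr \pi(f) \, \mathrm{d}\nu(\pi)$ for all $f \in \cH$.

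Let $K \leq G$ be compact and open. We put $e_K = 1_K/\mu(K)$. The subalgebra $\cH(K)$ of functions supported in $K$ is an algebraic direct sum of matrix algebras, one for each irreducible representation $\sigma$ of $K$. If $e$ is a minimal projection in the summand of $\sigma$, then $\vphi(e) = \dim\sigma/\mu(K)$ and $\cH e \cong \ind \sigma$. The multiplicity of $\sigma$ in a smooth representation $V$ is $\dim eV$.

\subsection{Groups acting on trees}\label{sec:trees}

Let $G$ act properly and cocompactly on a locally finite tree $T$. After passing to the barycentric subdivision if there are inversions, $G$ preserves an orientation of $T$.

\begin{description}
\item[Path expressions.] See \cite{Se}. Fix a set $X$ of representatives of the vertex orbits. Fix a set $Y$ of representatives of the orbits of positively oriented edges, such that each $y \in Y$ has its origin $x_y$ in $X$. Write the terminus of $y$ as $g_y x_y'$ with $g_y \in G$ and $x_y' \in X$. We say that $g_y$ leads from $x_y$ to $x_y'$ and that $g_y^{-1}$ leads from $x'_y$ to $x_y$. A \emph{path expression} from $x_0$ to $x_n$ is a product
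\begin{equation}\label{eq:path}
g = k_0\, g_{y_1}^{\epsilon_1}\, k_1 \cdots g_{y_n}^{\epsilon_n}\, k_n ,
\end{equation}
where $x_i \in X$, $k_i \in G_{x_i}$, $\epsilon_i = \pm 1$, and $g_{y_i}^{\epsilon_i}$ leads from $x_{i-1}$ to $x_i$. It traces a path of length $n$ from $x_0$ to $gx_n$ in $T$. Given $x, x' \in X$, every $g \in G$ has a path expression from $x'$ to $x$, obtained by following the geodesic from $x'$ to $gx$. The path traced by \eqref{eq:path} backtracks at step $i$ only if $y_i = y_{i+1} =: y$ and $\epsilon_i = -\epsilon_{i+1}$, and if moreover $k_i \in G_y$ in the case $\epsilon_i = -1$, or $k_i \in g_y^{-1}G_yg_y$ in the case $\epsilon_i = 1$.

\item[Boundary transitive groups.] If $G$ is boundary transitive on a thick tree $T$, then the stabiliser $K$ of a vertex $x$ is transitive on $\partial T$ and on every sphere around $x$, and it is 2-transitive on the neighbours of $x$ \cite[Lemma 3.1.1]{BM}. So $G$ is transitive on geometric edges. It is generated by compact subgroups and hence unimodular. Its maximal compact subgroups are the stabilisers of vertices and of inverted edges.
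\end{description}

\begin{lemma}\label{lem:growth}
Let $G$ be boundary transitive and let $F \subset \rM_k(\cH)$ be finite. The products of at most $n$ elements of $F$ span a space of dimension $O(n)$.
\end{lemma}

\begin{proof}
Let $K = G_x$ be as above. There are an open subgroup $U \leq K$ and $C>0$ such that all entries of elements of $F$ are $U$-biinvariant and supported in $\{g \mid \dist(x,gx) \leq C\}$. The entries of the products are $U$-biinvariant and supported in $\{g \mid \dist(x,gx) \leq Cn\}$. This set consists of at most $Cn+1$ double cosets of $K$, hence of at most $(Cn+1)[K:U]^2$ double cosets of $U$.
\end{proof}

The next estimate is a standard form of Haagerup's inequality \cite{Ha}.

\begin{lemma}\label{lem:decay}
Let $G$ be boundary transitive, and let $S_n$ be the cardinality of the sphere of radius $n$ around $x$. If $v,v'$ are smooth vectors of a tempered representation $\pi$, then
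\[
|\langle \pi(g)v,v' \rangle| = O\bigl((n+1)S_n^{-1/2}\bigr), \qquad n = \dist(x,gx).
\]
\end{lemma}

\begin{proof}
Fix an end of $T$. A geodesic of length $n$ makes $k$ steps towards this end and then $n-k$ steps away from it. Applying the Schur test for each $k$, we see that summation over spheres of radius $n$ has norm $O((n+1)S_n^{1/2})$ on square summable functions on the vertices. So the same bound holds for the norm of $1_{KgK}$ in the regular representation. Let $U \unlhd K$ be an open subgroup fixing $v$ and $v'$. Since $0 \leq 1_{UgU} \leq 1_{KgK}$, the bound also holds for $\|\pi(1_{UgU})\|$. Now divide by $\mu(UgU) \geq \mu(K) S_n/[K:U]^2$.
\end{proof}

\subsection{Freeness}\label{sec:free}

Let $\tr$ be a faithful normal tracial state on a von Neumann algebra. An element is \emph{centred} if its trace vanishes, and we put $f^\circ = f - \tr(f)1$. Two unital $*$-subalgebras are \emph{free} if all alternating products of centred elements are centred. In this case, alternating products of members of centred orthonormal families of the two algebras are orthonormal. We refer to \cite{VDN} for this background.

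\begin{lemma}\label{lem:bigfree}
Let $\cD_1, \cD_2$ be free unital $*$-subalgebras with $\dim \cD_1 \geq 3$ and $\dim \cD_2 \geq 2$. Then they generate a non-amenable von Neumann algebra. Moreover, $\cD_1 \cup \cD_2$ contains three elements whose products of length $2n$ span a space of dimension at least $2^n$, for every $n$.
\end{lemma}

\begin{proof}
The weak closures of $\cD_1$ and $\cD_2$ are free, and they contain finite dimensional unital $*$-subalgebras of dimensions at least $3$ and $2$. The free product of these has an interpolated free group factor as a direct summand \cite[Theorem 4.6]{Dy}. This proves non-amenability, as in \cite{HR}. Next, choose centred orthonormal $f_1,f_2 \in \cD_1$ and a centred unit vector $h \in \cD_2$. The $2^n$ products $f_{i_1}h \cdots f_{i_n}h$ are orthonormal.
\end{proof}

The algebra $\CC[\Dinf]$ is the universal unital $*$-algebra generated by two projections $p$ and $q$. The element $\mathbf{t} = 1 - (p-q)^2$ is central and satisfies $pqp = \mathbf{t}p$, and $\CC[\Dinf]$ is a free $\CC[\mathbf t]$-module. For $t \in \CC \setminus \{0,1\}$, the quotient by $\mathbf t - t$ is $\rM_2(\CC)$. We denote its simple module by $\rho_t$. It is unitarisable if and only if $0<t<1$. The remaining simple modules are the four characters $\rho_{ij}$ with $i \in \{1,2\}$ and $j \in \{3,4\}$, where $\rho_{ij}(p) = \delta_{i1}$ and $\rho_{ij}(q) = \delta_{j3}$. In the unitary dual, $\rho_t$ converges to $\rho_{13}$ and $\rho_{24}$ as $t \to 1$, and to $\rho_{14}$ and $\rho_{23}$ as $t \to 0$.

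The following is Voiculescu's computation of the joint distribution of two free projections.

\begin{theorem}[{See \cite[Example 3.6.7]{VDN}}]\label{thm:voiculescu}
Let $d_1, \dots, d_4 > 0$ satisfy $d_1+d_2 = d_3+d_4 = D$. Let $p,q$ be free projections with $\tr(p) = d_1/D$ and $\tr(q) = d_3/D$. Then $D \tr(f(p,q)) = \int \Tr \rho(f) \,\mathrm{d}\nu(\rho)$ for all $f \in \CC[\Dinf]$, where $\nu$ is the measure \eqref{eq:plancherel} with $\rho_t$ and $\rho_{ij}$ in place of $\pi_t$ and $\pi_{ij}$.
\end{theorem}

\section{Generators for Hecke algebras of groups acting on trees}\label{sec:generators}

In this section and the next one, $G$ is unimodular and acts properly and cocompactly on a locally finite tree. We use the notation of Section~\ref{sec:trees}. The finitely many groups $G_x$, $x \in X$, are commensurable. So we can normalise $\mu$ such that every $1/\mu(G_x)$ is an integer.

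\begin{description}
\item[Types and words.] A \emph{type at $x \in X$} is an equivalence class of irreducible representations of $G_x$. Types at different vertices are regarded as different. For each type $\sigma$ at $x$, fix a minimal projection $e_\sigma$ in the corresponding summand of $\cH(G_x)$. The weight $d(\sigma) = \vphi(e_\sigma)$ is a positive integer. A \emph{word} is a finite non-empty sequence of types, which we call its letters. Its weight is the sum of the weights of its letters.

\item[Morphisms.] For words $\ba = (\sigma_i)$ and $\bb = (\sigma_j')$, let $\Hom(\ba,\bb)$ be the space of matrices $(f_{ji})$ with $f_{ji} \in e_{\sigma'_j}\cH e_{\sigma_i}$. These spaces form a $*$-category. The identity $1_\ba$ is the diagonal matrix with entries $e_{\sigma_i}$. If $\ba$ has length $k$, then $\End(\ba)$ is a subalgebra of the von Neumann algebra $1_\ba \rM_k(\rL(G)) 1_\ba$, which we equip with the tracial state $\vphi/d(\ba)$.

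\item[Scalar morphisms.] A morphism is \emph{scalar} if $f_{ji} \in \CC e_{\sigma_i}$ whenever $\sigma_j' = \sigma_i$, and $f_{ji} = 0$ otherwise. If all letters of $\ba$ and $\bb$ are types at $x$, then the scalar morphisms are exactly those with entries in $\cH(G_x)$.

\item[Relations.] A \emph{relation} is a pair $r = (y,\tau)$, where $y \in Y$ and $\tau$ is an equivalence class of irreducible representations of $G_y$. Fix a minimal projection $e_\tau$ in the corresponding summand of $\cH(G_y)$. Decompose $e_\tau$ into minimal projections of $\cH(G_{x_y})$, and $g_y^{-1}e_\tau g_y$ into minimal projections of $\cH(G_{x_y'})$. We obtain words $\ba_r$ and $\bb_r$, consisting of types at $x_y$ and at $x_y'$, and columns $\alpha_r$ over $\cH(G_{x_y})$ and $\beta_r$ over $\cH(G_{x'_y})$, such that
\[
\alpha_r^*\alpha_r = e_\tau, \qquad \alpha_r\alpha_r^* = 1_{\ba_r}, \qquad \beta_r^*\beta_r = g_y^{-1}e_\tau g_y, \qquad \beta_r\beta_r^* = 1_{\bb_r}.
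\]
Then $u_r = \beta_r\, g_y^{-1} \alpha_r^*$ is a unitary in $\Hom(\ba_r,\bb_r)$. Since $\vphi$ is a trace, $\ba_r$ and $\bb_r$ have the same weight. We call it the weight of $r$.
\end{description}

A \emph{monomial} of length $n \geq 0$ is a composition
\begin{equation}\label{eq:monomial}
m_0\, u_{r_1}^{\epsilon_1}\, m_1 \cdots u_{r_n}^{\epsilon_n}\, m_n
\end{equation}
with scalar morphisms $m_i$ and signs $\epsilon_i = \pm 1$. It is \emph{reduced} if $n \geq 1$ and $\vphi(m_i) = 0$ for all $0<i<n$ such that $r_i = r_{i+1}$ and $\epsilon_i = -\epsilon_{i+1}$.

\begin{lemma}\label{lem:generation}
Every morphism is a sum of monomials.
\end{lemma}

\begin{proof}
It suffices to consider morphisms between single types. Let $\cC(\sigma,\sigma') \subset e_{\sigma'}\cH e_\sigma$ be the span of the monomials. Fix a type $\sigma$ at $x_0$. For $x \in X$ put
\[
E_x = \sum_{\sigma' \text{ at } x} \cH(G_x)\, \cC(\sigma,\sigma') .
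\]
Then $e_\sigma \in E_{x_0}$ and $G_xE_x = E_x$, and $e_{\sigma'}E_x = \cC(\sigma,\sigma')$ for every type $\sigma'$ at $x$.

Let $y \in Y$, let $\sigma'$ be a type at $x_y$, and let $h \in \cH(G_{x_y})e_{\sigma'}$. Using matrix units of $\cH(G_y)$, we can write $h$ as a finite sum of terms $f^*fh$ with $f \in e_\tau \cH(G_y)$ for some $\tau$. For $r = (y,\tau)$ we have $g_y^{-1}e_\tau = \beta_r^*u_r\alpha_r$, so that
\[
g_y^{-1} f^*fh = (g_y^{-1}f^*g_y\, \beta_r^*)\; u_r \;(\alpha_r fh).
\]
The first factor has entries in $\cH(G_{x_y'})$ and the last one is a scalar morphism. Hence $g_y^{-1}E_{x_y} \subset E_{x_y'}$. By symmetry, $g_yE_{x_y'} \subset E_{x_y}$.

Every $g \in G$ has a path expression from $x$ to $x_0$, so $ge_\sigma \in E_x$ for all $x \in X$. Thus $\cC(\sigma,\sigma')$ contains the elements $e_{\sigma'}ge_\sigma$, which span $e_{\sigma'}\cH e_\sigma$.
\end{proof}

\begin{lemma}\label{lem:reduced}
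A reduced monomial which is an endomorphism has trace zero.
\end{lemma}

\begin{proof}
Write $r_i = (y_i,\tau_i)$ in \eqref{eq:monomial}. A non-zero diagonal entry, indexed by a type at $x$, has the form
\[
h_0\, g_{y_1}^{-\epsilon_1}\, h_1 \cdots g_{y_n}^{-\epsilon_n}\, h_n ,
\]
where each $h_i$ is supported in a vertex stabiliser. So every $g$ in its support has a path expression from $x$ to $x$ of length $n$, with $k_i$ in the support of $h_i$. We show that this path does not backtrack. It then follows that $gx \neq x$, so the entry vanishes at $1$.

Suppose that $y_i = y_{i+1} = y$, $\epsilon_i = 1$ and $\epsilon_{i+1} = -1$. Then $h_i = \alpha_{r_i}^*m_i\alpha_{r_{i+1}}$. Restriction of functions to $G_y$ is an $\cH(G_y)$-bimodule map, so $h_i|_{G_y} \in e_{\tau_i}\cH(G_y)e_{\tau_{i+1}}$. This space is zero if $\tau_i \neq \tau_{i+1}$. Otherwise it is $\CC e_{\tau_i}$, and $h_i(1) = \vphi(m_i) = 0$. In both cases $h_i$ vanishes on $G_y$, which excludes backtracking at step $i$. For the opposite signs, use $\beta$ and $g_y^{-1}G_yg_y$ instead.
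\end{proof}

For a relation $r$, let $\cC_r$ be the $*$-subcategory spanned by the monomials that do not involve $u_r$. We write $\End_r(\ba)$ for its endomorphism algebras. A composition
\[
f_0\, u_r^{\epsilon_1} f_1 \cdots u_r^{\epsilon_n} f_n, \qquad n \geq 1, \quad f_i \in \cC_r,
\]
is \emph{$r$-reduced} if $\vphi(f_i) = 0$ for all $0<i<n$ such that $\epsilon_i = -\epsilon_{i+1}$.

\begin{proposition}\label{prop:r-reduced}
An $r$-reduced endomorphism has trace zero.
\end{proposition}

\begin{proof}
For a relation $r'$ and a scalar endomorphism $m$, the element $u_{r'}^{\epsilon} m u_{r'}^{-\epsilon}$ is the sum of $u_{r'}^{\epsilon} m^\circ u_{r'}^{-\epsilon}$ and a multiple of the identity. By induction on the length of monomials, each $f_i$ is therefore the sum of a scalar morphism $m_i$ and of reduced monomials not involving $u_r$. If $f_i$ is an endomorphism, then $\vphi(m_i) = \vphi(f_i)$ by Lemma~\ref{lem:reduced}. Expanding the composition now gives a sum of reduced monomials, and Lemma~\ref{lem:reduced} applies again.
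\end{proof}

\section{Minimal types and blocks}

We now eliminate all types that can be expressed through other ones. The next proposition is the only place where integrality of the weights is used. If a word $\omega(\sigma)$ and a morphism $\theta_\sigma \in \Hom(\sigma,\omega(\sigma))$ are given for each letter $\sigma$ of $\ba$, we write $\omega(\ba)$ for the concatenation and $\theta_\ba$ for the direct sum.

\begin{proposition}\label{prop:elimination}
There are a set of types, called \emph{minimal}, a set of relations, called \emph{essential}, and for every type $\sigma$ a word $\omega(\sigma)$ in minimal types together with a unitary $\theta_\sigma \in \Hom(\sigma,\omega(\sigma))$, such that the following holds for $v_r = \theta_{\bb_r}u_r\theta_{\ba_r}^*$.
\begin{enumerate}
\item If $\sigma$ is minimal, then $\omega(\sigma) = \sigma$ and $\theta_\sigma = e_\sigma$.
\item Every $\theta_\sigma$ is a sum of monomials involving only inessential relations.
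\item If $r$ is inessential, then $v_r$ is an identity morphism.
\item If $r$ is essential, then either $\omega(\ba_r) = \omega(\bb_r)$ is a single letter, or both $\omega(\ba_r)$ and $\omega(\bb_r)$ have length at least two.
\end{enumerate}
\end{proposition}

\begin{proof}
We treat the types and relations of weight $n$, assuming that those of smaller weight have been treated. Define a graph $\Gamma_n$, with loops and multiple edges allowed, as follows. Its vertices are the types of weight $n$ and one further vertex $\ast$. Its edges are the relations of weight $n$. The two ends of $r$ correspond to the words $\ba_r$ and $\bb_r$. An end is attached to $\sigma$ if the word is the single letter $\sigma$, and to $\ast$ if the word has length at least two. In the second case all letters have weight less than $n$. So $\omega$ and $\theta$ are already defined on the word, and its image under $\omega$ has length at least two.

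Choose a spanning tree in each connected component of $\Gamma_n$. Root it at $\ast$ if it contains $\ast$, and at an arbitrary vertex otherwise. The roots different from $\ast$ are declared minimal, and we define $\omega$ and $\theta$ on them by (i). The edges outside the spanning trees are declared essential.

For the other types $\sigma$ of weight $n$, we proceed by induction on the distance to the root. Let $r$ be the edge leading from $\sigma$ towards the root. If $\ba_r = \sigma$, put $\omega(\sigma) = \omega(\bb_r)$ and $\theta_\sigma = \theta_{\bb_r}u_r$. If $\bb_r = \sigma$, put $\omega(\sigma) = \omega(\ba_r)$ and $\theta_\sigma = \theta_{\ba_r}u_r^*$. This gives (ii) and (iii).

Both ends of an essential relation lie in the same component of $\Gamma_n$. If the root of this component is a minimal type $\sigma$, then $\omega$ maps both words to $\sigma$. If the root is $\ast$, then $\omega$ maps both to words of length at least two. This proves (iv).
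\end{proof}

We fix such data. An essential relation is called a \emph{loop} in the first case of (iv), and \emph{branching} in the second. Its \emph{letters} are the letters of $\omega(\ba_r)$ and $\omega(\bb_r)$.

\begin{definition}
A \emph{block} is a class of the equivalence relation on minimal types generated by being letters of the same essential relation. Each essential relation belongs to exactly one block. A block is
\begin{itemize}
\item \emph{cuspidal} if it has no essential relation,
\item a \emph{circle} if it has exactly one essential relation, and this is a loop,
\item \emph{dihedral} if it has exactly one essential relation $r$, and $\omega(\ba_r) = (\sigma_1,\sigma_2)$, $\omega(\bb_r) = (\sigma_3,\sigma_4)$ with four distinct letters,
\item \emph{wild} otherwise.
\end{itemize}
\end{definition}

Conjugation by the unitaries $\theta_\ba$ maps scalar morphisms to scalar morphisms and $u_r$ to $v_r$. It fixes all morphisms between words in minimal types. So Lemma~\ref{lem:generation} shows that such morphisms are sums of compositions
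\begin{equation}\label{eq:v-monomial}
m_0\, v_{r_1}^{\epsilon_1}\, m_1 \cdots v_{r_n}^{\epsilon_n}\, m_n \qquad \text{with } m_i \text{ scalar and } r_i \text{ essential}.
\end{equation}
In particular, $e_{\sigma'}\cH e_\sigma = 0$ if $\sigma$ and $\sigma'$ lie in different blocks.

Let $U$ be an open subgroup of some $G_x$, $x \in X$. Decomposing $e_U$ in $\cH(G_x)$ and using $e_\sigma = \theta_\sigma^*\theta_\sigma$, we obtain a finite sum
\begin{equation}\label{eq:unit}
e_U = \sum_l h_l^*h_l, \qquad h_l \in e_{\sigma_l}\cH, \quad \sigma_l \text{ minimal}.
\end{equation}
For a block $c$, let $\cH_c$ be the ideal of $\cH$ generated by the $e_\sigma$ with $\sigma \in c$. These $*$-ideals annihilate each other, and they span $\cH$ by \eqref{eq:unit}. Since $f^*f = 0$ implies $f=0$, we conclude that
\begin{equation}\label{eq:blocks}
\cH = \bigoplus_c \cH_c .
\end{equation}
So $\Cstar(G)$ is the $c_0$-direct sum of the closures $\overline{\cH_c}$, and every smooth representation $V$ is the direct sum of its components $\cH_cV$. The component in $c$ is non-zero if and only if some type in $c$ occurs in $V$.

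\begin{lemma}\label{lem:freeness}
Let $r$ be essential and put $\ba = \omega(\ba_r)$, $\bb = \omega(\bb_r)$.
\begin{enumerate}
\item The subalgebras $\End_r(\ba)$ and $v_r^*\End_r(\bb)v_r$ of $\End(\ba)$ are free.
\item If $r$ is a loop, then $\vphi(v_r^n) = 0$ for all $n \neq 0$.
\item If $\sigma$ is a letter of $r$ and $r' \neq r$ is essential, then $\dim\End_{r'}(\sigma) \geq 2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The unitaries $\theta_\sigma$ lie in $\cC_r$, so Proposition~\ref{prop:r-reduced} holds with $v_r$ in place of $u_r$. This gives (i) and (ii).

For (iii), note that $v_r \in \cC_{r'}$. If $r$ is a loop, apply (ii). Otherwise we may assume by symmetry that $\sigma$ is a letter of $\ba$. Let $p \in \End(\ba)$ be the projection onto one occurrence of $\sigma$, and let $q$ be the conjugate by $v_r^*$ of the projection onto one letter of $\bb$. These projections are free and different from $0$ and $1$. Freeness gives
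\begin{equation}\label{eq:pqp}
\tr(pq^\circ p) = 0, \qquad \tr\bigl((pq^\circ p)^2\bigr) = \tr(p)^2\tr\bigl((q^\circ)^2\bigr) > 0 .
\end{equation}
So $pqp$ is not a multiple of $p$, and it defines a non-scalar element of $\End_{r'}(\sigma)$.
\end{proof}

If a block $c$ is not wild, we attach a word $\ba$ to it. In the cuspidal and circle cases, $\ba$ is the only type in $c$. In the dihedral case, $\ba = (\sigma_1,\sigma_2)$. For a representation $V$, let $V_\ba$ be the direct sum of the spaces $e_\sigma V$ over the letters of $\ba$. It is an $\End(\ba)$-module.

\begin{proposition}\label{prop:tame}
Let $c$ be a cuspidal, circle or dihedral block.
\begin{enumerate}
\item The $*$-algebra $\End(\ba)$ is isomorphic to $\CC$, $\CC[\ZZ]$ or $\CC[\Dinf]$, respectively. In the second case, its generator $\mathbf z$ satisfies $\vphi(\mathbf z^n) = 0$ for $n \neq 0$. In the third case, its generators $p,q$ are free, and $p$, $1-p$, $q$, $1-q$ are Murray--von Neumann equivalent to $e_{\sigma_1}, \dots, e_{\sigma_4}$.
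\item The functor $V \mapsto V_\ba$ is an equivalence from non-degenerate $\cH_c$-modules to $\End(\ba)$-modules.
\item The ideal $\overline{\cH_c}$ of $\Cstar(G)$ is Morita equivalent to the enveloping $\Cstar$-algebra of $\End(\ba)$. On unitary representations this equivalence is also given by $V \mapsto V_\ba$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The cuspidal case is immediate from \eqref{eq:v-monomial}. In the circle case, $\End(\ba)$ is spanned by the powers of $\mathbf z = v_r$. They are orthogonal by Lemma~\ref{lem:freeness}.

In the dihedral case, let $p$ be the projection onto $\sigma_1$, and let $q$ be the conjugate by $v_r^*$ of the projection onto $\sigma_3$. There are no non-zero scalar morphisms between $(\sigma_1,\sigma_2)$ and $(\sigma_3,\sigma_4)$, and the scalar endomorphisms of both words are diagonal. So \eqref{eq:v-monomial} shows that $p$ and $q$ generate $\End(\ba)$. They are free by Lemma~\ref{lem:freeness}. Hence $1$ and the alternating products of $p^\circ$ and $q^\circ$ are linearly independent, and the surjection $\CC[\Dinf] \to \End(\ba)$ is injective.

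(ii) Let $k$ be the length of $\ba$. For every $\sigma \in c$ there is an isometry in $\Hom(\sigma,\ba)$. So $1_\ba$ is a full idempotent in $\rM_k(\cH_c)$, which is an algebra with local units. The claim is then standard Morita theory.

(iii) The projection $1_\ba$ is also full in $\rM_k(\overline{\cH_c})$, and its corner is a $\Cstar$-completion of $\End(\ba)$. It remains to show that every $*$-representation of $\End(\ba)$ on a Hilbert space $W$ comes from a unitary representation of $G$.

Let $R = \cH^k 1_\ba$, a space of rows. Equip $R \otimes_{\End(\ba)} W$ with the Hermitian form $\langle f \otimes \xi, f' \otimes \xi' \rangle = \langle (f'^*f)\xi,\xi' \rangle$. Given $f_1, \dots, f_n \in R$, choose $U$ with $e_Uf_i = f_i$ for all $i$, and apply \eqref{eq:unit}. The terms with $\sigma_l \notin c$ annihilate the $f_i$. For the others, choose isometries $\iota_l \in \Hom(\sigma_l,\ba)$. Then
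\[
f_j^*f_i = \sum_l (\iota_lh_lf_j)^*(\iota_lh_lf_i), \qquad \iota_lh_lf_i \in \End(\ba).
\]
So the form is positive semi-definite. It is invariant under the smooth action of $G$ by left translation. The separated completion is a unitary representation $V$ of $G$ with $V_\ba \cong W$.
\end{proof}

\begin{proposition}\label{prop:wild}
If $c$ is wild, there is a word $\ba$ with letters in $c$ such that $\End(\ba)$ contains free unital $*$-subalgebras of dimensions at least $3$ and $2$.
\end{proposition}

\begin{proof}
Choose an essential relation $r$ of $c$, branching if possible. Put $v = v_r$, $\ba = \omega(\ba_r)$ and $\bb = \omega(\bb_r)$.

If $r$ is a loop, then all essential relations of $c$ are loops. So $c$ consists of one type and has a second loop $r'$. The powers of $v_{r'}$ show that $\End_r(\ba) = \End_r(\bb)$ is infinite dimensional, and Lemma~\ref{lem:freeness}(i) finishes the proof.

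Assume that $r$ is branching. The projections onto the letters show that $\End_r(\ba)$ and $\End_r(\bb)$ have dimension at least $2$. By Lemma~\ref{lem:freeness}(i), we are done if one of them has dimension at least $3$. We distinguish three cases.

\emph{Case 1. There is another essential relation in $c$.} By the definition of a block, some other essential relation shares a letter $\sigma$ with $r$. Then $\dim \End_r(\sigma) \geq 2$ by Lemma~\ref{lem:freeness}(iii). The word among $\ba,\bb$ containing $\sigma$ has length at least two, so its algebra has dimension at least $3$.

\emph{Case 2. One of $\ba,\bb$ has length at least three or contains a letter twice.} Then its scalar endomorphisms already have dimension at least $3$.

\emph{Case 3. Neither of the above holds.} Since $c$ is not dihedral, $\ba$ and $\bb$ have a common letter $\sigma$. Let $m \in \Hom(\bb,\ba)$ be the scalar morphism which is the identity on $\sigma$ and zero elsewhere. Put
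\[
f = mv, \qquad p = ff^* = mm^*, \qquad q = f^*f = v^*m^*mv .
\]
Let $\mathcal{A}$ be the unital algebra generated by the free projections $p$ and $q$. Then $\cD = \CC1 + f^*\mathcal{A}f$ is a $*$-algebra, since $ff^* \in \mathcal A$. It contains $1$, $q$ and $f^*pqpf$, which are linearly independent by \eqref{eq:pqp}. We show that $\cD$ is free from $\CC 1 + \CC p$.

The algebra $\mathcal A$ is spanned by $1$ and the alternating products of $p^\circ$ and $q^\circ = v^*(m^*m)^\circ v$. Moreover, $f^*f$ and $f^*p^\circ f$ are multiples of $q$. So $\cD$ is spanned by $1$, by $q^\circ$, and by the elements $v^*m^*hmv$, where $h$ is an alternating product containing $q^\circ$. Apart from $1$, all of these are $r$-reduced compositions that begin with $v^*$ and end with $v$. By Proposition~\ref{prop:r-reduced} they are centred, so they span the centred part of $\cD$. Alternating products of such compositions with $p^\circ$ are again $r$-reduced, and hence centred. This proves freeness.
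\end{proof}

\section{Proof of Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:D}}

The weights and the Plancherel measure scale in the same way with $\mu$. So we may use the normalisation of Section~\ref{sec:generators}.

\begin{proof}[Proof of Theorem \ref{thm:D}]
The decomposition is \eqref{eq:blocks}. Suppose that $c$ is wild. By Proposition~\ref{prop:wild} and Lemma~\ref{lem:bigfree}, the finite von Neumann algebra $1_\ba\rM_k(\rL(G))1_\ba$ has a non-amenable subalgebra for some word $\ba$ with letters in $c$. So it is non-amenable, and the same follows for the summand of $\rL(G)$ generated by $\cH_c$.

Suppose that $c$ is not wild. Proposition~\ref{prop:tame} gives the Morita equivalences stated in Theorem~\ref{thm:A}, and hence the topology of this part of the dual. In the cuspidal case, the only simple module corresponds to $\cH e_\sigma \cong \ind\sigma$. In the circle case, let $\pi_z$ correspond to the character $\mathbf z \mapsto z$. In the dihedral case, let $\pi_t$ and $\pi_{ij}$ correspond to $\rho_t$ and $\rho_{ij}$. The unitary $v_r$ gives the isomorphism $\ind\sigma_1 \oplus \ind\sigma_2 \cong \ind\sigma_3 \oplus \ind\sigma_4$. The multiplicities of $\sigma_1, \dots, \sigma_4$ are the ranks of $p$, $1-p$, $q$ and $1-q$, so they are as stated in Theorem~\ref{thm:B}.

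Let $\nu$ be the measure on the block given in Theorem~\ref{thm:B}. Each minimal type occurs at most once in each irreducible representation $\pi$ of the block. So by \eqref{eq:unit}, the rank of $\pi(f)$ is bounded independently of $\pi$ for every $f \in \cH$. We have to show that the traces $\vphi$ and $f \mapsto \int \Tr\pi(f)\,\mathrm{d}\nu(\pi)$ agree on $\cH_c$. Since $1_\ba$ is full, a trace on $\cH_c$ is determined by the trace it induces on $\End(\ba)$. There, equality is trivial in the cuspidal case. In the circle case it is the formula $\vphi(\mathbf z^n) = d(\sigma)\delta_{n0}$. In the dihedral case it is Theorem~\ref{thm:voiculescu}.

The square integrable representations are the atoms of $\nu$, and the tempered ones form its support. We have $t_+ = 1$ if and only if $d_1+d_3 = d_2+d_4 = D$, and $t_- = 0$ if and only if $d_1+d_4 = d_2+d_3 = D$. Together with the limits of $\rho_t$ recalled in Section~\ref{sec:free}, this gives the last assertions of Theorem~\ref{thm:B}.
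\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
A boundary transitive group satisfies the assumptions of Theorem~\ref{thm:D}, so it suffices to exclude wild blocks. If there were one, Proposition~\ref{prop:wild} and Lemma~\ref{lem:bigfree} would give three matrices over $\cH$ whose products of length $2n$ span a space of dimension at least $2^n$. This contradicts Lemma~\ref{lem:growth}.
\end{proof}

\section{Applications to principal series}\label{sec:principal}

In this section $G$ is boundary transitive. We prove Theorem~\ref{thm:C} and compare it with Olshanskii's classification.

\subsection{Parabolic induction}

Fix distinct ends $\xi,\eta$ and an element $w \in G$ exchanging them. Put $P = G_\xi$ and $M = G_\xi \cap G_\eta$. Then $M = M_0 \rtimes \langle a \rangle$, where $M_0$ is the compact pointwise stabiliser of the line $(\xi,\eta)$ and $a$ is hyperbolic with repelling end $\xi$. The group $P$ consists of those $g$ for which $\{a^nga^{-n} \mid n \geq 0\}$ is relatively compact. The group $M$ is described in the same way with $n \in \ZZ$. Put
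\[
\con(a) = \{g \in G \mid a^nga^{-n} \to 1 \text{ as } n \to \infty\}, \qquad N = \overline{\con(a)}, \qquad N^- = \overline{\con(a^{-1})}.
\]
We use the following results of Baumgartner and Willis \cite[Section 3]{BW}. The subgroup $\con(a)$ is normal in $P$, and $P = \con(a)M$. Moreover, $M \cap N = M \cap N^-$. This group, which we denote by $J$, is the intersection of the subgroups tidy for $a$. Each tidy subgroup meets $M$ in a compact open subgroup normalised by $a$.

These facts have the following consequences.
\begin{itemize}
\item The group $N$ is transitive on $\partial T \setminus \{\xi\}$, with stabiliser $J$. Its elements are elliptic and fix $\xi$, so $N$ is an increasing union of compact open subgroups.
\item We have $\Lambda = P/N = M/J = \Lambda_0 \rtimes \langle a \rangle$ with $\Lambda_0 = M_0/J$. This group has a basis of identity neighbourhoods consisting of compact open normal subgroups. So its irreducible smooth representations factor through finite-by-cyclic groups and are finite dimensional.
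\item Since $waw^{-1} \in a^{-1}M_0$, we have $wNw^{-1} = N^-$. So $w$ normalises $J$ and acts on $\Lambda$. We put $\chi^w(g) = \chi(wgw^{-1})$.
\end{itemize}

Let $\chi$ be an irreducible smooth representation of $\Lambda$. For $s \in \CC^\times$, let $\psi_s$ be the character of $\Lambda/\Lambda_0$ with $\psi_s(a) = s$. The inertial class of $\chi$ is $\{\chi\psi_s \mid s \in \CC^\times\}$, taken up to isomorphism. Comparing determinants at $a$ shows that $\{s \mid \chi\psi_s \cong \chi\}$ is finite, say of order $k$. Choose the base point $\chi$ unitary. Then $\zeta = s^k$ identifies the class with $\CC^\times$, and its unitary members with the unit circle. We say that a statement holds for \emph{generic} $\chi$ if it has finitely many exceptions in each class. Since $(\chi\psi_s)^w = \chi^w\psi_{1/s}$, determinants also show that $\chi^w \not\cong \chi$ for generic $\chi$.

For $g \in P$, let $\delta(g)$ be the factor by which conjugation by $g$ scales the Haar measure of $N$. The principal series $I(\chi)$ is the representation of $G$ by right translation on the smooth functions $f$ satisfying $f(gg') = \delta^{1/2}(g)\chi(g)f(g')$ for $g \in P$ and $g' \in G$. It is admissible, since $P \backslash G$ is compact. If $\chi$ is unitary, then $I(\chi)$ is unitary, and it is tempered because $P$ is amenable.

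Let $\Jac(V)$ be the space of $N$-coinvariants of a smooth representation $V$, with the action of $\Lambda$ twisted by $\delta^{-1/2}$. This functor is exact, since $N$ is an increasing union of compact open subgroups. Frobenius reciprocity reads
\begin{equation}\label{eq:frobenius}
\Hom_G(V,I(\chi)) = \Hom_\Lambda(\Jac(V),\chi).
\end{equation}

\begin{lemma}\label{lem:geometric}
The representation $\Jac(I(\chi))$ has length two, with composition factors $\chi$ and $\chi^w$. For generic $\chi$ it is their direct sum.
\end{lemma}

\begin{proof}
We have $G = P \sqcup PwN$. Evaluation at $1$ gives the quotient $\chi$. Via $f \mapsto (n \mapsto f(wn))$, the kernel of the evaluation is the space of locally constant compactly supported functions on $J \backslash N$ with values in the space of $\chi$. Here we use that $\chi$ is trivial on $wJw^{-1} = J$. The $N$-coinvariants of this space are given by $f \mapsto \int_N f(wn)\,\mathrm{d}n$. Translating $f$ by $g \in M$ multiplies the integral by
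\[
\delta(g)\,\delta^{1/2}(wgw^{-1})\,\chi^w(g) = \delta^{1/2}(g)\chi^w(g).
\]
This proves the first claim.

Since $\Lambda_0$ acts semisimply, all $\Jac(I(\chi\psi_s))$ factor through one finite-by-cyclic quotient of $\Lambda$. Some power $a^l$ with $l \geq 1$ is central in this quotient. It acts on the two composition factors by constant multiples of $s^l$ and $s^{-l}$. These scalars differ for generic $s$, and then the extension splits.
\end{proof}

It follows from \eqref{eq:frobenius}, exactness and Lemma~\ref{lem:geometric} that
\begin{equation}\label{eq:two}
\text{if } 0 \neq V \text{ embeds into } I(\chi) \text{ and into } I(\chi'), \text{ then } \chi' \cong \chi \text{ or } \chi' \cong \chi^w .
\end{equation}
By Mackey's formula, the restriction of $I(\chi\psi_s)$ to a compact open subgroup does not depend on $s$. So the multiplicities of all types are constant along an inertial class, and so is the set of blocks in which $I(\chi)$ has a non-zero component.

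\begin{proof}[Proof of Theorem \ref{thm:C}]
\emph{Step 1: proof of \textup{(i)}.} If the representation in a cuspidal block embedded into $I(\chi)$, it would embed into every $I(\chi\psi_s)$. This contradicts \eqref{eq:two}.

Let $V$ be irreducible and lie in a non-cuspidal block, with word $\ba$. Let $K$ be the stabiliser of a vertex $x$ on the axis of $a$. Since $G = PK$, the representation $\Jac(V)$ is finitely generated. If it is non-zero, it has an irreducible quotient $\chi$, and $V$ embeds into $I(\chi)$ by \eqref{eq:frobenius}.

Suppose that $\Jac(V) = 0$. As $\con(a)$ is dense in $N$, the space $V$ is spanned by the vectors $gv - v$ with $g \in \con(a)$. For a smooth functional $v'$ we have $\langle a^n(gv-v),v' \rangle = 0$ as soon as $a^nga^{-n}$ fixes $v'$. So every smooth matrix coefficient vanishes at $a^n$ for large $n$. Transitivity of $K$ on spheres gives $G = \bigcup_{n \geq 0}Ka^nC$ for a compact set $C$. Since smooth vectors have only finitely many translates under a compact set, all smooth matrix coefficients are compactly supported. Hence $V$ embeds into $\cH$.

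The non-zero finite dimensional $\End(\ba)$-module $V_\ba$ then embeds into the space of columns $1_\ba\cH^ke_U$ for some $U$, where $k$ is the length of $\ba$. With \eqref{eq:unit} and isometries $\iota_l \in \Hom(\sigma_l,\ba)$ for those $\sigma_l$ that lie in the block, the map $f \mapsto (fh_l^*\iota_l^*)_l$ embeds this space into a free $\End(\ba)$-module. But free modules are torsion free over $\CC[\mathbf z]$, respectively $\CC[\mathbf t]$. This is a contradiction.

\emph{Step 2: the block of an inertial class.} For generic $\chi$ we have $\End_G(I(\chi)) = \CC$, by \eqref{eq:frobenius} and Lemma~\ref{lem:geometric}. So all $I(\chi)$ in one inertial class lie in a single block, which is not cuspidal by Step 1. The dimension of $I(\chi)_\ba$ is finite and constant along the class.

For generic $\chi$, the central element $\mathbf z$, respectively $\mathbf t$, acts on $I(\chi)_\ba$ by a scalar $\lambda(\chi)$. Restriction of functions to $K$ identifies all $I(\chi\psi_s)$ with one vector space. On it, each element of $\cH$ acts by a Laurent polynomial in $s$ whose coefficients are operators of finite rank. Taking traces, we see that $\lambda$ is a Laurent polynomial in $s$, and hence in $\zeta$. By continuity, the central element acts by $\lambda(\chi)$ for every $\chi$ in the class.

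Only finitely many irreducible representations of the block have a given central value. So \eqref{eq:two} shows that $\lambda$ is not constant. Hence, for generic $\chi$, the algebra $\End(\ba)$ acts on $I(\chi)_\ba$ through $\CC$ or $\rM_2(\CC)$, with trivial commutant. It follows that $I(\chi)_\ba$ has dimension $1$ in the circle case and $2$ in the dihedral case. Therefore
\begin{equation}\label{eq:identify}
I(\chi) \cong \pi_{\lambda(\chi)}
\end{equation}
for every $\chi$, except when the block is dihedral and $\lambda(\chi) \in \{0,1\}$. In that case $I(\chi)$ has length two.

\emph{Step 3: proof of \textup{(ii)} and \textup{(iii)}.} For generic $\chi$ there is a non-zero map $I(\chi) \to I(\chi^w)$, by \eqref{eq:frobenius} and Lemma~\ref{lem:geometric}. So the classes of $\chi$ and $\chi^w$ have the same block, and $\lambda(\chi^w) = \lambda(\chi)$ for all $\chi$. A non-constant Laurent polynomial omits at most one value. So two classes with the same block have a common irreducible principal series, and they agree modulo $w$ by \eqref{eq:two}. Every non-cuspidal block arises, by Step 1. This proves the bijection in (ii).

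Suppose that the class is not stable under $w$. By \eqref{eq:two} and \eqref{eq:identify}, the generic fibres of $\lambda$ are single points. So $\lambda = A\zeta^{\pm 1} + B$ with $A \neq 0$, and the value $B$ is omitted on the class and on its image under $w$. By Step 1, no irreducible representation of the block has central value $B$. Hence the block is a circle and $B = 0$. Unitary $\chi$ give unitary $I(\chi)$, so $|A| = 1$.

Suppose that the class is stable under $w$. Then $w$ acts by $\zeta \mapsto \zeta_0/\zeta$ with $|\zeta_0| = 1$. After changing the unitary base point, we may assume $\zeta_0 = 1$. The function $\lambda$ is invariant under $\zeta \mapsto 1/\zeta$, and its generic fibres have at most two points. So
\[
\lambda = A(\zeta + \zeta^{-1}) + B, \qquad A \neq 0 .
\]
This function takes the value $0$, so the block is dihedral. We have proved (ii) and (iii).

\emph{Step 4: proof of \textup{(iv)}.} We claim that $\lambda$ maps the unit circle onto $[t_-,t_+]$. Its image lies in this interval, by Theorem~\ref{thm:B} and because unitary principal series are tempered. Conversely, let $t_- < t < t_+$ and choose $\chi$ in the class with $\lambda(\chi) = t$. Then $I(\chi) \cong I(\chi^w) \cong \pi_t$ is tempered. We show that $\chi$ is unitary.

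The invariant pairing of $I(\chi)$ with the principal series of the contragredient $\chi^\vee$ is given by integration over $N^-$. Let $N_1 \leq N^-$ be a compact open subgroup containing $J$, and give it measure $1$. Let $f' \in I(\chi^\vee)$ be supported in $PN_1$, with constant value $v'$ on $N_1$. For $f \in I(\chi)$ we have
\[
\langle a^nf,f' \rangle = \delta^{1/2}(a)^n \int_{N_1} \langle \chi(a)^nf(a^{-n}ga^n),v' \rangle \,\mathrm{d}g .
\]
The element $a^{-1}$ contracts $N^-/J = \partial T \setminus \{\eta\}$ to $\xi$, uniformly on compact sets. Moreover, $f$ is constant on a neighbourhood of $J$. So for large $n$ the coefficient equals $\delta^{1/2}(a)^n\langle \chi(a)^nf(1),v' \rangle$.

Now $\delta(a)^{-n} = [N_x : N_{a^nx}]$. This is the number of vertices at distance $\dist(x,a^nx)$ from $x$ whose ray to $\xi$ passes through $x$. For $n \geq 1$ it is a fixed proportion of the whole sphere. Since $f(1)$ and $v'$ are arbitrary, Lemma~\ref{lem:decay} gives $\|\chi(a)^n\| = O(n)$. Writing $\chi$ as the twist of a unitary representation by $\psi_s$, we get $|s| \leq 1$. The same argument for $\chi^w$ gives $|s| \geq 1$. This proves the claim.

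It follows that $B = (t_+ + t_-)/2$ and $A = \pm(t_+ - t_-)/4$. Replacing $\zeta$ by $-\zeta$ if necessary, we may assume that $A>0$. This is formula \eqref{eq:t}. The reducibility points are the solutions of $\lambda = 0$ and $\lambda = 1$. Using $D^2 = (d_1+d_2)(d_3+d_4)$, we find the values stated in (iv).
\end{proof}

\subsection{Comparison with Olshanskii's classification}

Let $B$ be the pointwise stabiliser of an edge. After subdividing if necessary, we have $G = K_0 *_B K_1$. Write $[K_i:B] = n_i+1$. The action of $K_i$ on $K_i/B$ is 2-transitive, so its permutation representation is the sum of two inequivalent types, of dimensions $1$ and $n_i$. These four types are minimal, because their weights are smaller than $1/\mu(B)$, which is the least weight of a relation. So the relation given by the trivial representation of $B$ is essential and branching. Its block is therefore dihedral, and it consists of the irreducible representations with non-zero $B$-fixed vectors. For $\mu(B) = 1$ its weights are
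\[
(d_1,d_2,d_3,d_4) = \Bigl(\frac{1}{n_0+1}, \frac{n_0}{n_0+1}, \frac{1}{n_1+1}, \frac{n_1}{n_1+1}\Bigr).
\]
In this case \eqref{eq:plancherel} is the known Plancherel formula for the Iwahori--Hecke algebra of rank one \cite{Ma}. For instance, if $n_0 = n_1 = n$, the only atom is the Steinberg representation $\pi_{24}$, of mass $(n-1)/(n+1)$, and the reducibility points are $\zeta = n^{\pm 1}$ and $\zeta = -1$.

For the groups studied in \cite{Ol,Am,Sem}, all other irreducible unitary representations are compactly induced. We can now characterise this behaviour.

\begin{corollary}\label{cor:olshanskii}
For a boundary transitive group $G$, the following statements are equivalent.
\begin{itemize}
\item Every irreducible unitary representation without non-zero $B$-fixed vectors is induced from a maximal compact subgroup.
\item The contraction group $\con(a)$ is dense in the group of elliptic elements fixing $\xi$.
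\end{itemize}
\end{corollary}

\begin{proof}
A non-cuspidal block contains irreducible unitary representations that are not square integrable, and these are not induced from compact subgroups. So by Theorem~\ref{thm:B}, the first statement says that there is only one non-cuspidal block. By Theorem~\ref{thm:C}, this means that every irreducible smooth representation of $\Lambda$ is trivial on $\Lambda_0$. This is equivalent to $\Lambda_0 = 1$, which is the second statement.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Am} O.~Amann. \emph{Groups of tree-automorphisms and their unitary representations}. PhD thesis, ETH Z\"urich, 2003.

\bibitem{AG} P.~Ara and K.~R. Goodearl. $\Cstar$-algebras of separated graphs. \emph{J. Funct. Anal.} 261, 2011.

\bibitem{BW} U.~Baumgartner and G.~A. Willis. Contraction groups and scales of automorphisms of totally disconnected locally compact groups. \emph{Israel J. Math.} 142, 2004.

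\bibitem{Bg} G.~M. Bergman. Coproducts and some universal ring constructions. \emph{Trans. Amer. Math. Soc.} 200, 1974.

\bibitem{Ber} J.~N. Bernstein. Le ``centre'' de Bernstein (r\'edig\'e par P.~Deligne). In \emph{Repr\'esentations des groupes r\'eductifs sur un corps local}. Hermann, 1984.

\bibitem{BZ} I.~N. Bernstein and A.~V. Zelevinsky. Induced representations of reductive $p$-adic groups I. \emph{Ann. Sci. \'Ecole Norm. Sup.} 10, 1977.

\bibitem{BM} M.~Burger and S.~Mozes. Groups acting on trees: from local to global structure. \emph{Publ. Math. IH\'ES} 92, 2000.

\bibitem{CKM} P.-E. Caprace, M.~Kalantar and N.~Monod. A type I conjecture and boundary representations of hyperbolic groups. \emph{Proc. London Math. Soc.} 127, 2023.

\bibitem{Ca} W.~Casselman. \emph{Introduction to the theory of admissible representations of $p$-adic reductive groups}. Lecture notes, 1995.

\bibitem{Dy} K.~Dykema. Free products of hyperfinite von Neumann algebras and free dimension. \emph{Duke Math. J.} 69, 1993.

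\bibitem{FN} A.~Fig\`a-Talamanca and C.~Nebbia. \emph{Harmonic analysis and representation theory for groups acting on homogeneous trees}. Cambridge University Press, 1991.

\bibitem{Ha} U.~Haagerup. An example of a non nuclear $\Cstar$-algebra, which has the metric approximation property. \emph{Invent. Math.} 50, 1979.

\bibitem{HM} C.~Houdayer and B.~Morando. The type I conjecture for locally compact groups acting on trees. arXiv:2611.34793, 2026.

\bibitem{HR} C.~Houdayer and S.~Raum. Locally compact groups acting on trees, the type I conjecture and non-amenable von Neumann algebras. \emph{Comment. Math. Helv.} 94, 2019.

\bibitem{Ma} H.~Matsumoto. \emph{Analyse harmonique dans les syst\`emes de Tits bornologiques de type affine}. Lecture Notes in Mathematics 590. Springer, 1977.

\bibitem{Ne} C.~Nebbia. Groups of isometries of a tree and the CCR property. \emph{Rocky Mountain J. Math.} 29, 1999.

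\bibitem{Ol} G.~I. Olshanskii. Classification of irreducible representations of groups of automorphisms of Bruhat--Tits trees. \emph{Funct. Anal. Appl.} 11, 1977.

\bibitem{Sem} L.~Semal. Radu groups acting on trees are CCR. \emph{J. Aust. Math. Soc.}, 2024.

\bibitem{Se} J.-P. Serre. \emph{Trees}. Springer, 1980.

\bibitem{So} M.~Solleveld. Endomorphism algebras and Hecke algebras for reductive $p$-adic groups. \emph{J. Algebra} 606, 2022.

\bibitem{Vo} D.~A. Vogan. The algebraic structure of the representations of semisimple Lie groups I. \emph{Ann. of Math.} 109, 1979.

\bibitem{VDN} D.~V. Voiculescu, K.~J. Dykema and A.~Nica. \emph{Free random variables}. CRM Monograph Series 1. American Mathematical Society, 1992.

\bibitem{Wa} J.-L. Waldspurger. La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra). \emph{J. Inst. Math. Jussieu} 2, 2003.

\bibitem{We} M.~H. Weissman. An induction theorem for groups acting on trees. \emph{Represent. Theory} 23, 2019.

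\end{thebibliography}

\end{document}
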